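\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp thresholds for generalized Schr\"odinger maximal operators]{Sharp thresholds in all dimensions for generalizations of the non-elliptic Schr\"odinger maximal operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_t^Pf$ be the solution of the dispersive equation with real polynomial symbol $P$ and initial data $f\in H^s(\bR^n)$. If the leading form $P_k$ is nonsingular and $s>1/2$, then $T_t^Pf\to f$ almost everywhere as $t\to0$. Chu recently found many symbols for which $1/2$ cannot be lowered. We prove the converse in every dimension: the threshold equals $1/2$ if and only if $P_k$ restricts to a nonconstant affine function on some line. In particular, for generic symbols of any degree $k\geq 2n-1$, convergence holds for an exponent $s<1/2$ depending only on $n$. We also show that the threshold is exactly $(d-1)/2d$ when the highest order of contact between the graph of $P_k$ and a non-horizontal line is a sufficiently large integer $d$ and a determinant condition holds.
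\end{abstract}

\maketitle

\section{Introduction}
To a polynomial $P\in\bR[X_1,\dots,X_n]$ we associate the operators
\[
T_t^Pf(x)=\frac1{(2\pi)^n}\int_{\bR^n}\hat f(\xi)e^{i(x\cdot\xi+P(\xi)t)}\,d\xi .
\]
The function $U=T_t^Pf$ satisfies $\partial_tU=iP(D)U$ and $U(\cdot,0)=f$, where $D=-i\nabla$. Carleson's problem \cite{Car80} is to decide for which $s$ one has
\begin{equation}\label{eq:conv}
\lim_{t\to0}T_t^Pf(x)=f(x)\quad\text{a.e., for every }f\in H^s(\bR^n).
\end{equation}
Let $s(P)$ be the infimum of the exponents $s$ for which
\begin{equation}\label{eq:max}
\|\sup_{0<t<1}|T_t^Pf|\|_{L^1(B_n(0,1))}\le C_s\|f\|_{H^s(\bR^n)}.
\end{equation}
Then \eqref{eq:conv} is true for $s>s(P)$ and false for $s<s(P)$; see \cite[Appendix A]{Pie20}.

For $P=X_1^2+\dots+X_n^2$ the threshold is $n/(2(n+1))$. This is due to Carleson and to Dahlberg and Kenig \cite{DK82} when $n=1$. For $n\ge2$ it combines the counterexample of Bourgain \cite{Bou16} with the estimates of Du, Guth, and Li \cite{DGL17} and Du and Zhang \cite{DZ19}; the endpoint is treated in the recent preprints \cite{Ope26}. For nondegenerate indefinite quadratic forms, Rogers, Vargas, and Vega \cite{RVV06} found that $s(P)=1/2$.

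Now let $P$ have degree $k\ge2$ and leading form $P_k$. We call $P_k$ \emph{nonsingular} if $\nabla P_k\ne0$ on $\bR^n\setminus\{0\}$. In that case $1/4\le s(P)\le1/2$, by \cite{Sjo98} and \cite{BD91,RVV06}. Arithmetic counterexamples raised the lower bound for diagonal forms \cite{ACP23}, and then for larger classes \cite{EPV22,CP23}, and Chu and Pierce \cite[\S1.3]{CP23} asked what happens for a generic form. Chu \cite{Chu26} recently proved the much stronger lower bounds
\[
s_d=\frac{d-1}{2d},\qquad s_\infty=\frac12
\]
for forms that have a term linear in $X_1$ and no terms of degree $2,\dots,d-1$ in $X_1$. Upper bounds below $1/2$ have been obtained for elliptic phases \cite{Bou13,CK18} and for some phases of finite type \cite{LZZ21}. We know of no such bound for a generic form of degree $k\geq3$ in $n\ge3$ variables.

This paper supplies upper bounds, and shows that Chu's mechanism is the only one that produces the threshold $1/2$. Define the \emph{contact order} $d(P)\in\{2,\dots,k\}\cup\{\infty\}$ as the supremum of the integers $d$ for which there exist $a,v\in\bR^n$ and $c\ne0$ with
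\begin{equation}\label{eq:contact}
P_k(a+uv)=P_k(a)+cu+O(|u|^d)\qquad\text{as }u\to0.
\end{equation}
So $d(P)=\infty$ exactly when $P_k$ is affine and nonconstant on some line. Chu's construction gives $s(P)\ge s_{d(P)}$ for every $P$ (Lemma \ref{lem:lower}). Our first result is a dichotomy.

\begin{thm}\label{thm:main}
Let $n,k\ge2$. There exists $\eta(n,k)>0$ with the following property. Let $P\in\bR[X_1,\dots,X_n]$ have degree $k$, and assume that $P_k$ is nonsingular or that $P=P_k$. Then
\[
s(P)=\tfrac12\quad\text{if }d(P)=\infty,\qquad\qquad s(P)\le\tfrac12-\eta(n,k)\quad\text{if }d(P)<\infty.
\]
\end{thm}

No curvature is assumed. Some restriction on the lower-order terms is needed when $P_k$ is singular: the symbol $X_1^2+X_2$ has contact order $2$, but its flow translates the second variable, so that $s(P)\ge1/2$.

Our second result gives exact thresholds below $1/2$. A linearly independent pair $a,v\in\bR^n$ is \emph{$r$-flat} if $\partial_v^jP_k(a)=0$ for $2\le j\le r$. We say that $P_k$ is \emph{$r$-regular} if every $r$-flat pair satisfies
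\begin{equation}\label{eq:regular}
\det\big(\nabla P_k(a),\ \partial_v\nabla P_k(a),\ \dots,\ \partial_v^{n-1}\nabla P_k(a)\big)\ne0 .
\end{equation}

\begin{thm}\label{thm:sharp}
Let $r\ge n\ge2$. There exists an integer $d_0=d_0(n,r)$ with the following property. Let $P\in\bR[X_1,\dots,X_n]$ have any degree $k\ge2$, let $P_k$ be nonsingular and $r$-regular, and put $d=d(P)$. Then
\[
s_d\le s(P)\le s_{\max(d,d_0)}.
\]
In particular, $s(P)=(d-1)/2d$ whenever $d_0\le d<\infty$.
\end{thm}

The upper bounds in both theorems hold with $L^2$ in place of $L^1$ in \eqref{eq:max}. The Schr\"odinger equation itself, for which $d=2$ and $s(P)=s_{n+1}$, shows that a condition of the type $d\ge d_0$ is necessary.

We record three consequences. A property holds for a \emph{generic} element of a vector space if it holds outside a proper algebraic subset. The first corollary concerns the question of Chu and Pierce. It determines the degrees in which the classical range $s>1/2$ can generically be improved.

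\begin{cor}\label{cor:generic}
Let $n\ge2$. There exists $\eta_n>0$ such that, for every $k\ge2n-1$, polynomials of degree $k$ with generic leading form satisfy $s(P)\le1/2-\eta_n$. For $2\le k\le2n-2$, there is a nonempty Euclidean open set of leading forms for which $s(P)=1/2$.
\end{cor}

Next, let $L_{k,d}$ be the space of forms of degree $k$ in $n$ variables in which the monomials $X_1^jX_2^{k-j}$ with $2\le j\le d-1$ do not occur. Every form with contact order $d\ge3$ lies in $L_{k,d}$ after a linear change of variables.

\begin{cor}\label{cor:stratum}
Let $n\ge2$, let $d$ be sufficiently large in terms of $n$, and let $k\ge d+4$. If $P_k$ is a generic element of $L_{k,d}$, then $s(P)=(d-1)/2d$.
\end{cor}

The last corollary treats the symbols of \cite{ACP23}.

\begin{cor}\label{cor:diagonal}
Let $n,k\ge2$ and $P_k=X_1^k+\dots+X_n^k$. Then $s(P)<1/2$ if and only if $k$ is even or $k>n$.
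\end{cor}

Our values of $\eta$ are very small and our $d_0$ is very large. In particular, we do not find the exact value of $s(P)$ for a generic form of high degree, whose contact order is at most $2n$.

\subsection{Method of proof}
For a bounded Borel set $\Omega\subset\bR^{n+1}$, let $\cM(\Omega)$ be the least constant such that
\[
\int_{\bR^n}\sup_{t\in\bR}|F(x,t)|^2dx\le\cM(\Omega)\|F\|_{L^2(\bR^{n+1})}^2
\]
for all $F\in L^2$ with \emph{spectrum in} $\Omega$, meaning that $\hat F=0$ a.e.\ outside $\Omega$. Put
\[
\Phi(\xi,\tau)=\tau-P_k(\xi),\qquad \Gamma_\delta=\{(\xi,\tau):1/4\le|\xi|\le2,\ |\Phi(\xi,\tau)|\le\delta\}.
\]
The trivial bound $\cM(\Gamma_\delta)\ll1$ corresponds to $s>1/2$. Both theorems will be deduced from the following estimates.

\begin{thm}\label{thm:tech}
Let $n,k\ge2$, and suppose that $d=d(P)$ is finite.
\begin{enumerate}
\item[(i)] There exists $\gamma=\gamma(n,k)>0$ such that $\cM(\Gamma_\delta)\ll\delta^\gamma$.
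\item[(ii)] For $r\ge n$ there exists $d_0(n,r)$ such that, if $P_k$ is $r$-regular and $k\ge r+2$, then $\cM(\Gamma_\delta)\ll_\alpha\delta^{(1-\alpha)/\max(d,d_0)}$ for every $\alpha>0$.
\end{enumerate}
\end{thm}

To estimate $\cM$ we restrict $F$ to the graph of an arbitrary function $t=t(x)$. Most of the measure of this graph lies in a sparse set of unit cubes. Using optimal transport, we construct a convex function whose gradient is small, but whose Hessian is large in some direction $\omega$ near each of these cubes. A positive commutator argument then shows that if a polynomial $\Psi$ is small on the spectrum of $F$, only the frequencies at which $\partial_\omega\Psi$ is also small contribute on the graph. This step can be repeated at smaller scales, with new directions. Linear algebra combines the directions into one, along which $\Phi$ vanishes to high order. For (ii), condition \eqref{eq:regular} places the surviving frequencies in tubes, with bounded overlap between different directions. We rescale each tube and repeat, until its length is about $\delta^{1/d}$.

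Several ideas are borrowed. Passing to lower-dimensional frequency sets at smaller scales is modelled on Bourgain and Guth \cite{BG11} and on \cite{Bou13}, although we use neither multilinear restriction nor decoupling. The commutator argument goes back to Morawetz \cite{Mor68}, and Serre \cite{Ser18} tested conservation laws against optimal transport maps. The directions $\omega$ are a quantitative relative of the tangent fields of null sets studied by Alberti, Cs\"ornyei, and Preiss \cite{ACP05}. The repeated approximation and rescaling in (ii) is in the spirit of Pramanik and Seeger \cite{PS07}.

\subsection{Outline of paper}
Section \ref{sec:red} deduces Theorems \ref{thm:main} and \ref{thm:sharp} from Theorem \ref{thm:tech}. Section \ref{sec:graph} constructs the directions attached to a graph. The two parts of Theorem \ref{thm:tech} are proved in \S\ref{sec:i} and \S\ref{sec:ii}, and the corollaries in \S\ref{sec:special}.

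\subsection{Notation}
Points of $\bR^{n+1}$ are written $z=(x,t)$ and frequencies $\zeta=(\xi,\tau)$. The open $\ep$-neighborhood of a set $E$ is $N_\ep(E)$. We write $\sP$ for the space of real polynomials on $\bR^{n+1}$ of degree at most $k$, with the Euclidean norm of the coefficients. For a cube $Q$, the concentric cube with three times the side is $3Q$. The constants in $\ll$ and $O(\cdot)$, and constants called $C$, may depend on $n,k,P$ and on fixed parameters such as $r,\rho,m,c_0$. The number $\delta>0$ is always small in terms of these. Exponents depend only on the quantities indicated.

\section{The initial reductions}\label{sec:red}
We use three elementary properties of $\cM$.
\begin{enumerate}
\item[(M1)] $\cM$ is monotone, and $\cM(\Omega_1\cup\Omega_2)\le\cM(\Omega_1)+\cM(\Omega_2)$.
\item[(M2)] If $\Omega\subset\bR^n\times H$, then $\cM(\Omega)\le|H|$.
\item[(M3)] If $L$ is an invertible affine map with last coordinate $\tau_0+\lambda\tau$, then $\cM(L\Omega)=|\lambda|\cM(\Omega)$.
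\end{enumerate}
They follow, respectively, from orthogonality, from Fourier inversion in $t$ with the Cauchy--Schwarz inequality, and from a change of variables.

\begin{lemma}\label{lem:upper}
Suppose that $\cM(\Gamma_\delta)\ll\delta^\gamma$, where $0\le\gamma\le1$. If $P_k$ is nonsingular, then $s(P)\le(1-\gamma)/2$. If $P=P_k$, then $s(P)\le1/2-c\gamma$ for some $c=c(n,k)>0$.
\end{lemma}

\begin{proof}
Bounded frequencies are harmless, so by dyadic summation we may suppose that $\hat f$ is supported in $R/2\le|\xi|\le R$ with $R$ large. Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on $B_n(0,1)$ and with $\hat\chi$ supported in $B_n(0,1)$. Then $U(x,t)=\chi(x)T_t^Pf(x)$ satisfies the standard local smoothing estimate
\[
\|U\|_{L^2(\bR^{n+1})}^2\ll\int\frac{|\hat f(\xi)|^2}{|\nabla P(\xi)|}\,d\xi .
\]
To see this, split $\hat f$ according to which $|\partial_jP|$ is largest, and apply Plancherel's theorem in the variables $x_i$ with $i\ne j$. Substitute $\tau=P(\xi)$ on each of the at most $k$ intervals of monotonicity in $\xi_j$, apply Plancherel's theorem in $t$, and use the decay of $\chi$ to integrate in $x_j$.

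The function $U(x/R,t/R^k)$ has spectrum in $\Gamma_{C/R}$. Hence
\[
\int\sup_t|U|^2dx\ll R^{k-\gamma}\|U\|_2^2.
\]
If $P_k$ is nonsingular, this is $\ll R^{1-\gamma}\|f\|_2^2$, as required.

Now let $P=P_k$. Near each of its zeros, $P$ satisfies the gradient inequality $|P|\ll|\nabla P|^{1+\theta}$ with $\theta=\theta(n,k)>0$; see \cite{DK05}. By Euler's identity all critical points of $P$ are zeros, so the inequality holds on the unit sphere. Split $\hat f$ into the regions where $|\nabla P|\approx\lambda R^{k-1}$, with $\lambda\ll1$ dyadic. On such a region $|P|\ll\lambda^{1+\theta}R^k$. Using (M2) as well, the corresponding part of $U$ satisfies
\[
\int\sup_t|U|^2dx\ll R\lambda^{-1}\min(R^{-\gamma},\lambda^{1+\theta})\|f\|_2^2.
\]
Summing the square roots over $\lambda$ gives the claim with $c=\theta/(2+2\theta)$.
\end{proof}

The next lemma is the construction of \cite{Chu26}, which extends that of \cite{RVV06}, written without reference to coordinates.

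\begin{lemma}\label{lem:lower}
Every $P$ of degree $k\ge2$ satisfies $s(P)\ge s_{d(P)}$.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:contact} holds for an integer $d\ge2$. After a rotation and a rescaling of $u$, we may take $v$ to be the first basis vector $\mathbf e_1$. Let $S=R^{1-1/d}$, and let $\hat f$ be the indicator of $Ra+[0,S]\times[0,1]^{n-1}$. For $Ra+y$ in this box,
\[
P(Ra+y)=R^kP_k(a)+cR^{k-1}y_1+O(R^{k-1}).
\]
Let $|x|\le c_1$ and $cx_1<0$, and choose $t=-x_1/(cR^{k-1})$. The phase in $T_t^Pf(x)$ then varies by $O(c_1)$ over the box. If $c_1$ is a small constant, it follows that $|T_t^Pf(x)|\gg S$. Since $\|f\|_{H^s}\ll R^sS^{1/2}$ for $s\ge0$, the bound \eqref{eq:max} forces $s\ge s_d$.
\end{proof}

These lemmas and Theorem \ref{thm:tech}(i) imply Theorem \ref{thm:main}; when $d(P)=\infty$ we use Lemma \ref{lem:upper} with $\gamma=0$. In the same way, Theorem \ref{thm:tech}(ii) implies Theorem \ref{thm:sharp} when $d<\infty$ and $k\ge r+2$. The remaining cases of Theorem \ref{thm:sharp} follow from Theorem \ref{thm:main} after increasing $d_0(n,r)$.

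\section{Bounding $F$ on a graph}\label{sec:graph}
A \emph{graph measure} is the image $\mu$ of Lebesgue measure on $\bR^n$ under a Borel map $x\mapsto(x,t(x))$. Functions with bounded spectrum are continuous. Thus $\cM(\Omega)$ is also the best constant in $\int|F|^2d\mu\le\cM(\Omega)\|F\|_2^2$, uniformly over graph measures.

\subsection{A convex weight}

\begin{lemma}\label{lem:convex}
Let $Y$ be a finite nonempty set of lattice unit cubes in $\bR^{n+1}$. There exist a smooth convex function $\psi$ on $\bR^{n+1}$ and unit vectors $\omega_q$, for $q\in Y$, such that
\[
|\nabla\psi|\ll(\#Y)^{1/(n+1)},\qquad|\partial^\beta\psi|\ll_\beta1\ \text{ for }|\beta|\ge2,\qquad\nabla^2\psi\ge\omega_q\omega_q^T\ \text{ on }3q .
\]
\end{lemma}

\begin{proof}
Let $E$ be the union of the interiors of the cubes. Let $B$ be the ball about the origin with the same volume as $E$; its radius is $a\ll(\#Y)^{1/(n+1)}$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vil03}, there is a convex function $\varphi$ whose gradient pushes Lebesgue measure on $E$ forward to Lebesgue measure on $B$, and whose pointwise (Alexandrov) Hessian satisfies $\det\nabla^2\varphi=1$ a.e.\ on $E$. Replace $\varphi$ by the supremum of its affine minorants with slope in $\overline B$. This does not change $\varphi$ on $E$, and makes it $a$-Lipschitz on $\bR^{n+1}$.

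To bound the Hessian from above, we use the regularization of Lasry and Lions \cite{LL86}:
\[
\varphi_0(z)=\sup_w\big(\varphi(z+w)-|w|^2/2\big),\qquad\varphi_1(z)=\inf_w\big(\varphi_0(z+w)+|w|^2/2\big).
\]
Both functions are convex and $a$-Lipschitz. Put $h=|z|^2/2-\varphi$. Its Legendre transform is $h^*=|z|^2/2+\varphi_0$, so its convex envelope is $h^{**}=|z|^2/2-\varphi_1$. Hence $\varphi_1\ge\varphi$, and $0\le\nabla^2\varphi_1\le I$ in the sense of distributions.

We claim that $\operatorname{tr}\nabla^2\varphi_1\ge1$ a.e.\ on $E$. Let $z\in E$ be a point where $\varphi$ and $\varphi_1$ have second-order Taylor expansions and $\det\nabla^2\varphi(z)=1$. If $\varphi_1(z)=\varphi(z)$, then $\nabla^2\varphi_1(z)\ge\nabla^2\varphi(z)$, and the claim follows from the arithmetic-geometric mean inequality. Otherwise $h^{**}(z)<h(z)$. Since $h$ is continuous and superlinear, $(z,h^{**}(z))$ is then a nontrivial convex combination of points on the graph of $h$. So $h^{**}$ is affine on an open segment through $z$, and the second derivative of $\varphi_1$ along this segment is $1$. This proves the claim.

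For $q\in Y$, the matrix $\int_q\nabla^2\varphi_1$ therefore has an eigenvalue at least $1/(n+1)$. Let $\omega_q$ be a corresponding unit eigenvector. Take $\psi=\varphi_1*g$, where $g\in C_c^\infty$ is a fixed nonnegative function with $g\ge n+1$ on $[-2,2]^{n+1}$.
\end{proof}

\subsection{Gaining one derivative}

\begin{prop}\label{prop:step}
Let $\mu$ be a graph measure, let $K\ge2$ be a power of $2$, and put $\ep=K^{-1/4}$. There are unit vectors $\omega_Q$, indexed by the dyadic cubes $Q\subset\bR^{n+1}$ of side $K$ and depending only on $\mu$ and $K$, for which the following holds.

Let $\Omega\subset\{|\zeta|\le\rho\}$. Let $\Psi_1,\dots,\Psi_m\in\sP$ have norm at most $\rho$ and satisfy $|\Psi_l|\le\rho K^{-3(n+1)}$ on $\Omega$. If $F$ has spectrum in $\Omega$, then there are functions $F_Q$ with spectrum in
\[
\{\zeta\in N_\ep(\Omega):|\partial_{\omega_Q}\Psi_l(\zeta)|\le\ep\text{ for }1\le l\le m\}
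\]
such that
\[
\sum_Q\|F_Q\|_2^2\ll\|F\|_2^2,\qquad\sum_Q\int_Q|F-F_Q|^2d\mu\ll\ep^2\|F\|_2^2 .
\]
\end{prop}

\begin{proof}
Call $Q$ \emph{heavy} if it contains a lattice unit cube $q$ with $\mu(q)\ge1/K$. If $Q$ is not heavy, choose $\omega_Q$ arbitrarily and put $F_Q=0$. These cubes contribute at most $K^{-1}\sum_q\sup_q|F|^2\ll K^{-1}\|F\|_2^2$, by Sobolev embedding. From now on $Q$ runs over heavy cubes.

Put $M=K^{3(n+1)}$. A dyadic cube $B$ of side $M$ has $\mu(B)\le M^n$, so it contains at most $KM^n$ heavy cubes. Apply Lemma \ref{lem:convex} to these cubes dilated by $1/K$, and set $\psi_B(z)=K^2\psi(z/K)$. (If there are none, set $\psi_B=0$.) This defines the vectors $\omega_Q$. We have $\nabla^2\psi_B\ge\omega_Q\omega_Q^T$ on $3Q$ for $Q\subset B$, and
\[
|\nabla\psi_B|\ll K(KM^n)^{1/(n+1)}\le M/K,\qquad|\partial^\beta\psi_B|\ll K^{2-|\beta|}\quad(|\beta|\ge2).
\]
Let $\chi_B\ge0$ be a smooth bump at scale $M$ that equals $1$ on $3B$. The vector field $b=\sum_B\chi_B\nabla\psi_B$ satisfies
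\[
|b|\ll M/K,\qquad\nabla b=W+O(1/K),\qquad|\partial^\beta b|\ll1/K\quad(|\beta|\ge2),
\]
where $W=\sum_B\chi_B\nabla^2\psi_B$ is positive semidefinite.

Let $\Psi$ be one of the $\Psi_l$, and write $F_i=(\partial_i\Psi)(D)F$ for $1\le i\le n+1$. The operator $\Psi(D)$ is symmetric and $|\Psi|\ll1/M$ on $\Omega$. Therefore
\[
\langle[\Psi(D),b_i]F,F_i\rangle=\langle b_iF,\Psi(D)F_i\rangle-\langle b_i\Psi(D)F,F_i\rangle=O(K^{-1}\|F\|_2^2).
\]
On the other hand, Leibniz's rule gives
\[
[\Psi(D),b_i]F=\sum_{\beta\ne0}\frac{D^\beta b_i}{\beta!}\,(\partial^\beta\Psi)(D)F,
\]
and the terms with $|\beta|\ge2$ have $L^2$ norm $O(K^{-1}\|F\|_2)$. Summing over $i$, we obtain $\int\sum_{i,j}W_{ij}F_j\overline{F_i}\,dz\ll K^{-1}\|F\|_2^2$. Since the cubes $3Q$ have bounded overlap,
\begin{equation}\label{eq:morawetz}
\sum_Q\int_{3Q}|(\partial_{\omega_Q}\Psi)(D)F|^2dz\ll K^{-1}\|F\|_2^2 .
\end{equation}

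It remains to localize. Fix a smooth function $\phi$ that equals $1$ on $[0,1]^{n+1}$ and is supported in the triple of this cube. By a smooth Fourier cutoff, write $\phi=\phi'+\phi''$, where $\widehat{\phi'}$ is supported in $|\zeta|\le K^{1/2}$ and each Schwartz seminorm of $\phi''$ is $O(1/K)$. Let $\phi_Q,\phi_Q',\phi_Q''$ be the translated dilates adapted to $Q$. Then
\[
\sum_Q|\phi_Q'|^2\ll1,\qquad\sum_Q\big(|\phi_Q''|^2+|\partial^\beta\phi_Q'|^2\big)\ll K^{-2}\quad(\beta\ne0).
\]
The functions $G_Q=\phi_Q'F$ have spectrum in $N_\ep(\Omega)$, and $\sum_Q\|G_Q\|_2^2\ll\|F\|_2^2$. Leibniz's rule and \eqref{eq:morawetz} give
\[
\sum_Q\|(\partial_{\omega_Q}\Psi_l)(D)G_Q\|_2^2\ll K^{-1}\|F\|_2^2\qquad(1\le l\le m).
\]
Define $F_Q$ by restricting $\widehat{G_Q}$ to the set where $|\partial_{\omega_Q}\Psi_l|\le\ep$ for all $l$. By Plancherel's theorem,
\[
\sum_Q\|G_Q-F_Q\|_2^2\ll\ep^{-2}K^{-1}\|F\|_2^2=\ep^2\|F\|_2^2.
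\]
On $Q$ we have $F-F_Q=\phi_Q''F+(G_Q-F_Q)$. Applying (M2) to $F$ and to each $G_Q-F_Q$ completes the proof.
\end{proof}

\subsection{Gaining many derivatives in one direction}
It is essential for Theorem \ref{thm:sharp} that the exponent in the next proposition is independent of the degree $k$.

\begin{prop}\label{prop:direction}
For $r\ge1$ there exists $c=c(n,r)\in(0,1)$ with the following property. Given a graph measure $\mu$ and a small $\delta$, put $\ep=\delta^c$. There is a Borel map $\nu:\bR^{n+1}\to S^n$, depending only on $\mu,\delta,r$, such that the following holds.

Let $\Psi\in\sP$ have norm at most $\rho$, let $\Omega\subset\{|\zeta|\le\rho,\ |\Psi(\zeta)|\le\delta\}$, and for $\omega\in S^n$ define
\[
\Omega_\omega=\{\zeta\in\Omega:|\partial_\omega^j\Psi(\zeta)|\le\ep\text{ for }0\le j\le r\}.
\]
Then for every Borel set $\cN\subset S^n$ and every $F$ with spectrum in $\Omega$,
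\[
\int_{\nu^{-1}(\cN)}|F|^2d\mu\ll\Big(\ep+\sup_{\omega\in\cN}\cM(N_\ep(\Omega_\omega))\Big)\|F\|_2^2 .
\]
\end{prop}

\begin{proof}
Let $N=(n+1)r+1$ and $c=\frac12(12(n+1))^{-N}$. Put $\ep_0=\delta$. For $1\le i\le N$, let $K_i$ be the largest power of $2$ with $K_i^{3(n+1)}\le1/\ep_{i-1}$, and put $\ep_i=K_i^{-1/4}$. Then $\ep_N\ll\ep^2$. Let $\omega_i(z)$ be the vector that Proposition \ref{prop:step} assigns to the $K_i$-cube containing $z$. For a set of indices $S$, write $\partial_S=\prod_{i\in S}\partial_{\omega_i}$.

We apply Proposition \ref{prop:step} a total of $N$ times. After $i$ applications we have, for each $K_i$-cube $Q$, a function $F_Q$ with spectrum in
\begin{equation}\label{eq:subsets}
\{\zeta\in N_{C\ep_i}(\Omega):|\partial_S\Psi(\zeta)|\le C\ep_i\text{ for all }S\subset\{1,\dots,i\}\},
\end{equation}
where $\omega_1,\dots,\omega_i$ take their constant values on $Q$. The next application is to each $F_Q$, with the polynomials $\partial_S\Psi$, and we keep only the pieces indexed by subcubes of $Q$. At the end, summing over $K_N$-cubes,
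\begin{equation}\label{eq:iterated}
\sum_Q\|F_Q\|_2^2\ll\|F\|_2^2,\qquad\sum_Q\int_Q|F-F_Q|^2d\mu\ll\ep_N^2\|F\|_2^2 .
\end{equation}

Fix a $K_N$-cube $Q$, and consider the list $\omega_1,\dots,\omega_N$. Choose from it a basis of its span with the largest possible volume, and delete these entries. Do the same with the remaining list, $r$ times in all. At least one entry survives, and we let $\nu$ on $Q$ be such an entry. By Cramer's rule, $\nu$ is a linear combination of each of the $r$ bases with coefficients in $[-1,1]$.

For $j\le r$, expand the $j$ factors of $\partial_\nu^j$ in $j$ different bases. The bases use disjoint sets of indices, so $\partial_\nu^j$ is a bounded linear combination of operators $\partial_S$. Hence $|\partial_\nu^j\Psi|\ll\ep^2$ on the set \eqref{eq:subsets} with $i=N$. For small $\delta$, that set therefore lies in $N_\ep(\Omega_\nu)$. The proposition now follows from \eqref{eq:iterated}.
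\end{proof}

\section{Proof of Theorem \ref{thm:tech}(i)}\label{sec:i}
The graph of $P_k$ may contain horizontal lines, and we must show that they do no harm. For a subspace $\cV\subset\sP$ containing $\Phi$, put
\[
\Omega_\rho(\cV,\delta)=\{|\zeta|\le\rho:|\Psi(\zeta)|\le\delta\|\Psi\|\text{ for all }\Psi\in\cV\}.
\]
We prove by induction on the codimension $p$ of $\cV$ that
\begin{equation}\label{eq:induction}
\cM(\Omega_\rho(\cV,\delta))\ll_\rho\delta^{\gamma_p}\qquad\text{for every }\rho\ge1,
\end{equation}
uniformly in $\cV$, where $\gamma_p>0$ depends only on $n,k,p$. The case $\cV=\bR\Phi$ gives the theorem. If $p=0$, then $1\in\cV$ and the set is empty.

We need the effective \L ojasiewicz inequality \cite[Theorem 1]{BM24}. Let $g_1,g_2$ be polynomials, and suppose that on a compact semialgebraic set $g_2$ vanishes wherever $g_1$ does. Then $|g_2|^N\le C|g_1|$ on this set, where $N$ is bounded in terms of the dimension and the degrees of $g_1$, $g_2$ and the polynomials defining the set. Now if $\omega\in S^n$ and $\partial_\omega^j\Phi(\zeta)=0$ for $0\le j\le k$, then the line $\zeta+\bR\omega$ lies in the graph of $P_k$. Since $d(P)<\infty$, this forces $\omega_{n+1}=0$. Thus there is $\theta=\theta(n,k)\in(0,1]$ such that
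\begin{equation}\label{eq:loj}
|\omega_{n+1}|\ll\Big(\sum_{j=0}^k|\partial_\omega^j\Phi(\zeta)|\Big)^\theta\qquad(|\zeta|\le\rho+1,\ \omega\in S^n).
\end{equation}

Let $p\ge1$. Apply Proposition \ref{prop:step} to an orthonormal basis of $\cV$, with $K\approx\delta^{-1/(3(n+1))}$ and $\ep=K^{-1/4}$. This gives
\[
\cM(\Omega_\rho(\cV,\delta))\ll\ep^2+\sup_{\omega\in S^n}\cM(E_\omega),
\]
where
\[
E_\omega=\{|\zeta|\le\rho+1:|\Psi(\zeta)|+|\partial_\omega\Psi(\zeta)|\le C\ep\|\Psi\|\text{ for all }\Psi\in\cV\}.
\]
Fix $\omega$ with $E_\omega\ne\emptyset$. There are two cases.

Suppose first that some $\Psi\in\cV$ of norm $1$ has $\dist(\partial_\omega\Psi,\cV)\ge\ep^{1/2}$. Then $\cV'=\cV+\bR\,\partial_\omega\Psi$ has codimension $p-1$, and $E_\omega\subset\Omega_{\rho+1}(\cV',C\ep^{1/2})$. By induction, $\cM(E_\omega)\ll\ep^{\gamma_{p-1}/2}$.

Suppose instead that there is no such $\Psi$. By iteration, $\dist(\partial_\omega^j\Psi,\cV)\ll\ep^{1/2}\|\Psi\|$ for all $\Psi\in\cV$ and $j\le k$. Hence $|\partial_\omega^j\Psi|\ll\ep^{1/2}\|\Psi\|$ on $E_\omega$. Taking $\Psi=\Phi$ and using \eqref{eq:loj}, we find that $|\omega_{n+1}|\ll\sigma$, where $\sigma=\ep^{\theta/2}$. Choose a unit vector $v$ with $v_{n+1}=0$ and $|v-\omega|\ll\sigma$. Taylor's formula gives
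\begin{equation}\label{eq:cylinder}
|\Psi(\zeta+uv)|\ll\sigma\|\Psi\|\qquad(\Psi\in\cV,\ \zeta\in E_\omega,\ |u|\le\rho+2).
\end{equation}
The polynomial $\Lambda(\zeta)=v\cdot\zeta$ increases by $1$ from $\zeta$ to $\zeta+v$, so \eqref{eq:cylinder} implies $\dist(\Lambda,\cV)\gg1$. Let $\cV'=\cV+\bR\Lambda$, and let $\pi$ be the orthogonal projection onto $v^\perp$. By \eqref{eq:cylinder} again,
\[
E':=\pi(E_\omega)+[-\sigma,\sigma]v\subset\Omega_{\rho+2}(\cV',C\sigma).
\]
By induction, $\cM(E')\ll\sigma^{\gamma_{p-1}}$.

It remains to check that $\cM(E_\omega)\le\cM(E')$. After rotating the $x$ variables we may assume that $v=\mathbf e_1$; write $x=(x_1,x')$. Let $G$ have spectrum in $E_\omega$, and let $h\in L^2(\bR)$ have norm $1$ and spectrum in $[-\sigma,\sigma]$. For each $y\in\bR$, the function $h(x_1)G(y,x',t)$ has spectrum in $E'$. Thus
\[
\int\sup_t|G(y,x',t)|^2dx'\le\cM(E')\iint|G(y,x',t)|^2dx'dt.
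\]
Integration in $y$ gives the assertion. This proves \eqref{eq:induction} with $\gamma_p=\theta\gamma_{p-1}/(24(n+1))$ and $\gamma_0=1$. \qed

\section{Proof of Theorem \ref{thm:tech}(ii)}\label{sec:ii}

\subsection{Reduction to tubes}
For $\Psi\in\sP$ and $\zeta,\omega\in\bR^{n+1}$, put
\[
\Delta_\Psi(\zeta,\omega)=\det\big(\nabla_\xi\partial_\omega^j\Psi(\zeta)\big)_{0\le j<n}.
\]
We parametrize a non-horizontal line as $\ell(\tau)=(\xi_0+\tau v,\tau)$, and call $v$ its slope.

\begin{prop}\label{prop:tubes}
Let $r\ge n$, let $c,\ep,\Psi,\Omega,\Omega_\omega$ be as in Proposition \ref{prop:direction}, and put $\kappa=c/(2n^3)$. Let $c_0>0$. Suppose that, for every $\omega\in S^n$, the $\tau$-coordinates of the points $\zeta\in\Omega_\omega$ with $|\Delta_\Psi(\zeta,\omega)|<c_0$ lie in at most $\rho$ intervals of length $\rho\ep^{1/n^2}$. Then
\[
\cM(\Omega)\ll\delta^\kappa+\sup_T\cM(\Omega\cap T).
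\]
The supremum is over tubes $T=\{\ell(\tau)+(y,0):\tau\in I,\ |y|\le C\delta^\kappa\}$, where $I\subset[-\rho,\rho]$ is an interval, $|\xi_0|,|v|\le C$, and
\[
|\Psi(\ell(\tau))|\le C\delta^\kappa,\qquad|\Delta_\Psi(\ell(\tau),(v,1))|\ge c_0/8\qquad(\tau\in I).
\]
\end{prop}

\begin{proof}
Put $K=\delta^{-\kappa}$, so that $\ep\le1/K$ and $K^n\ep^{1/n^2}\le1/K$. Call $(\zeta,\omega)$ \emph{good} if $\zeta\in\Omega_\omega$ and $|\Delta_\Psi(\zeta,\omega)|\ge c_0$. Write $\omega=(\omega',\omega_{n+1})$. A good pair satisfies $|\omega\cdot\nabla\partial_\omega^j\Psi(\zeta)|\le\ep$ for $0\le j<n$, and solving for $\omega'$ gives $|\omega'|\ll\ep+|\omega_{n+1}|$. So the slope $\omega'/\omega_{n+1}$ lies in a bounded set.

Cover that set by $O(K^n)$ disjoint cubes $J$ of side $1/K$. Let $\cN_J$ consist of the unit vectors with slope in $J$, and let $U_J$ consist of the $\zeta$ for which $(\zeta,\omega)$ is good for some $\omega\in\cN_J$. The remaining unit vectors form one further class, for which $U_J=\emptyset$.

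Let $\mu$ be a graph measure, let $F$ have spectrum in $\Omega$, and define $F_J$ by restricting $\hat F$ to $U_J$. We apply Proposition \ref{prop:direction} to $F-F_J$, with the sets $\Omega\setminus U_J$ and $\cN_J$. By the hypothesis and (M2),
\[
\int_{\nu^{-1}(\cN_J)}|F-F_J|^2d\mu\ll\ep^{1/n^2}\|F\|_2^2.
\]
The map $\nu$ is the same for all $J$. Summing over $J$ therefore gives
\[
\int|F|^2d\mu\ll K^{-1}\|F\|_2^2+\sum_J\cM(U_J)\|F_J\|_2^2 .
\]
By (M1), it suffices to show that the sets $U_J$ have bounded overlap and that each is covered by $O(1)$ tubes.

Fix $\zeta$. The map $v\mapsto(\partial_{(v,1)}^j\Psi(\zeta))_{1\le j\le n}$ has Jacobian $n!\,\Delta_\Psi(\zeta,(v,1))$. At the slope of a good pair $(\zeta,\omega)$, the map is $O(\ep)$ and its Jacobian has absolute value at least $c_0$. By Taylor's formula, two such slopes satisfy $|v-v'|\ll\ep+|v-v'|^2$. Their distance is thus either $\ll\ep$ or $\gg1$. So $\zeta$ lies in $O(1)$ of the sets $U_J$.

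Next fix $J$ and $v\in J$, and define
\[
G(y,\tau)=\big(\partial_{(v,1)}^j\Psi(y+\tau v,\tau)\big)_{0\le j<n}.
\]
Since $r\geq n$, at points of $U_J$ we have $|G|+|\partial_\tau G|\ll1/K$ and $|\det\partial_yG|\ge c_0/2$. By the inverse function theorem, each such point is within $O(1/K)$ of a point with the same $\tau$ in the set
\[
\Sigma=\{G=0,\ |\det\partial_yG|>c_0/4,\ |\partial_\tau G|<C/K,\ |(y,\tau)|<C\}.
\]
This set is defined by a bounded number of polynomial conditions of bounded degree, so it has $O(1)$ connected components \cite[Chapter 7]{BPR06}. It is a curve on which $\tau$ is a local coordinate. Each component is therefore a graph $y=y(\tau)$ over an interval, and $|y'|=|(\partial_yG)^{-1}\partial_\tau G|\ll1/K$. In the original coordinates, the component stays within $O(1/K)$ of a line of slope $v$. Since $\Psi=0$ on $\Sigma$, these lines give the required tubes.
\end{proof}

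From now on $P_k$ is $r$-regular, $k\ge r+2$, and $d=d(P)<\infty$. We use Proposition \ref{prop:tubes} with $r+2$ in place of $r$. Let $\kappa$ be the resulting exponent, which depends only on $n$ and $r$, and set
\[
d_0=\lceil4n/\kappa^2\rceil,\qquad d_*=\max(d,d_0).
\]

\subsection{The first step}
We verify the hypothesis of Proposition \ref{prop:tubes} for $\Psi=\Phi$ and $\Omega=\Gamma_\delta$. Let $(\xi,\tau)\in\Omega_\omega$. Since $\omega_{n+1}=\omega'\cdot\nabla P_k(\xi)+O(\ep)$, we have $|\omega'|\gg1$.

Suppose first that $\omega'$ is a multiple of $v=\xi+hw$, where $w\perp\xi$ is a unit vector and $0\le h\le h_0$, for a small constant $h_0$. Write $P_k(\xi+uw)=\sum_ip_iu^i$. By homogeneity,
\begin{equation}\label{eq:radial}
P_k(\xi+uv)=\sum_{i=0}^kp_ih^iu^i(1+u)^{k-i}.
\end{equation}
The numbers $p_1,\dots,p_r$ cannot all vanish. If they did, $(\xi,w)$ would be $r$-flat, and $w$ would be orthogonal to every column in \eqref{eq:regular}. By compactness, $H=\sum_{i=0}^r|p_i|h^i\gg h^r$. So the terms of \eqref{eq:radial} with $i>r$ have coefficients $O(hH)$.

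The other terms sum to $(1+u)^{k-r}g(u)$, where $\deg g\le r$ and $\|g\|\approx H$. The second derivative of this product is $(1+u)^{k-r-2}g_1(u)$ with $\deg g_1\le r$. The map $g\mapsto g_1$ is injective, because a nonzero affine function has no double zero. Hence the Taylor coefficients of the product of orders $2,\dots,r+2$ determine $g$ linearly. The corresponding coefficients of \eqref{eq:radial} are $O(\ep)$, so $H\ll\ep+hH$. If $h_0$ is small enough, then $|P_k(\xi)|\le H\ll\ep$, and so $|\tau|\ll\ep$.

For all other $\omega$, the angle between the lines $\bR\omega'$ and $\bR\xi$ is bounded below. Compactness and $r$-regularity then give $|\Delta_\Phi(\zeta,\omega)|\ge c_0$, for a constant $c_0>0$ and small $\delta$. Thus Proposition \ref{prop:tubes} applies.

\subsection{Boxes}
For a line $\ell(\tau)=(\xi_0+\tau v,\tau)$, write
\[
b(\tau)=\Phi(\ell(\tau)),\qquad A(\tau)=\nabla_\xi\Phi(\ell(\tau)).
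\]
The Wronskian of $A$ is $\Delta_\Phi(\ell(\tau),(v,1))$. Let $I=[\tau_0-\lambda,\tau_0+\lambda]$. Suppose that $\xi_0,v,\tau_0,\lambda$ are $O(1)$, that the Wronskian at $\tau_0$ has absolute value $\gg1$, and that $|b|\le\sigma$ on $I$. We then call
\[
\Theta=\{\ell(\tau)+(y,0):\tau\in I,\ \lambda^j|A^{(j)}(\tau_0)\cdot y|\le\sigma\text{ for }0\le j<n\}
\]
a \emph{$\sigma$-box}. The constants in this definition may change at each of the boundedly many steps below. The first step shows that
\begin{equation}\label{eq:first}
\cM(\Gamma_\delta)\ll\delta^\kappa+\sup_\Theta\cM(\Gamma_\delta\cap\Theta),
\end{equation}
where $\Theta$ runs over $C\delta^\kappa$-boxes.

The contact order enters only through the length of a box. We have $b(\tau)=\tau-P_k(\xi_0+\tau v)$. If $b'(\tau_0)=\dots=b^{(d)}(\tau_0)=0$, then \eqref{eq:contact} would hold with $c=1$ and exponent $d+1$, which is impossible. By compactness, $\sum_{j=1}^d|b^{(j)}(\tau_0)|\gg1$. As $b$ is a polynomial of degree at most $k$, we also have $\lambda^j|b^{(j)}(\tau_0)|\ll\sigma$. With (M2), this gives
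\begin{equation}\label{eq:length}
\cM(\Gamma_\delta\cap\Theta)\le2\lambda\ll\sigma^{1/d_*}\qquad(\sigma\le1).
\end{equation}

\begin{lemma}\label{lem:box}
Fix $0<\alpha<\kappa/2$. Let $\Theta$ be a $\sigma$-box with $\delta^{1-\alpha}\le\sigma\ll\delta^\kappa$. Then
\[
\cM(\Gamma_\delta\cap\Theta)\ll\delta^{1/d_*}+\sup_{\Theta_1}\cM(\Gamma_\delta\cap\Theta_1),
\]
where $\Theta_1$ runs over $\sigma_1$-boxes with $\sigma_1\ll\delta^{\alpha\kappa}\sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:length} we may assume that $\lambda\ge\delta^{1/d_*}$, and we know that $\lambda\to0$ as $\delta\to0$. Since $d_*\ge4n/\kappa$,
\begin{equation}\label{eq:thin}
\sigma\lambda^{-2n}\ll\delta^{\kappa/2}.
\end{equation}
Assign to the point $\ell(\tau)+(y,0)$ the affine coordinates
\[
w_j=\sigma^{-1}\lambda^jA^{(j)}(\tau_0)\cdot y\quad(0\le j<n),\qquad u=(\tau-\tau_0)/\lambda .
\]
They identify $\Theta$ with $[-1,1]^{n+1}$. Let $y_0,\dots,y_{n-1}$ be the basis dual to the vectors $A^{(j)}(\tau_0)$. Then $y=\sigma\sum_j\lambda^{-j}w_jy_j$, so $|y|\ll\sigma\lambda^{1-n}|w|$.

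We have $\Phi=b(\tau)+A(\tau)\cdot y+O(|y|^2)$. By \eqref{eq:thin}, for bounded $(w,u)$,
\begin{equation}\label{eq:scroll}
\sigma^{-1}\Phi=\Psi(w,u)+O(\delta^{\kappa/2}),\qquad\Psi(w,u)=w\cdot\tilde A(u)+\tilde b(u).
\end{equation}
Here $\tilde b(u)=\sigma^{-1}b(\tau_0+\lambda u)$ has bounded coefficients, and
\[
\tilde A_j(u)=\lambda^{-j}y_j\cdot A(\tau_0+\lambda u)=u^j/j!+O(\lambda),
\]
where the error is a polynomial with coefficients $O(\lambda)$. So $\|\Psi\|\ll1$, and the Wronskian $\tilde W$ of $\tilde A$ is $1+O(\lambda)$ on $[-1,1]$. The image $\Omega$ of $\Gamma_\delta\cap\Theta$ lies in $\{|\Psi|\le\delta_1\}$, where
\[
\delta_1=\delta/\sigma+C\delta^{\kappa/2}\ll\delta^\alpha .
\]

We check the hypothesis of Proposition \ref{prop:tubes}, with $\delta_1$ in place of $\delta$ and $\ep=\delta_1^c$. For $1\le j\le n$,
\[
\partial_\omega^j\Psi=\omega_{n+1}^{j-1}\big(j\,\omega'\cdot\tilde A^{(j-1)}(u)+O(|\omega_{n+1}|)\big),\qquad\Delta_\Psi=\omega_{n+1}^{n(n-1)/2}\,\tilde W(u).
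\]
Suppose that $|\omega_{n+1}|\ge\ep^{1/n}$. On $\Omega_\omega$ we then have $|\omega'\cdot\tilde A^{(j-1)}(u)|\ll|\omega_{n+1}|$ for $1\le j\le n$, and so $|\omega'|\ll|\omega_{n+1}|$. Hence $|\omega_{n+1}|\gg1$ and $|\Delta_\Psi|\gg1$ there. Suppose instead that $|\omega_{n+1}|<\ep^{1/n}$. Then $g=\omega'\cdot\tilde A$ satisfies $|g(u)|\ll\ep^{1/n}$ on $\Omega_\omega$, while $\sum_{j<n}|g^{(j)}|\gg1$ on $[-1,1]$. Since $g$ is a polynomial of degree at most $k$, this confines $u$ to $O(1)$ intervals of length $O(\ep^{1/n^2})$.

Proposition \ref{prop:tubes} and (M3) now give
\[
\cM(\Gamma_\delta\cap\Theta)\ll\lambda\delta_1^\kappa+\sup_T\cM(\Gamma_\delta\cap T),
\]
where the tubes $T$ have been cut to $|u|\le1$ and mapped back to the original coordinates. By \eqref{eq:length} and the inequality $1/d_*\le\kappa^2/2$,
\[
\lambda\delta_1^\kappa\ll\sigma^{1/d_*}(\delta/\sigma)^\kappa+\delta^{\kappa^2/2}\ll\delta^{1/d_*}.
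\]

It remains to place each $T$ in a $\sigma_1$-box with $\sigma_1=C\sigma\delta_1^\kappa$. Let $\ell_1$ be its line, with associated functions $b_1,A_1$. Let $I_1\subset I$ be its interval, with center $\tau_1=\tau_0+\lambda u_1$ and radius $\lambda_1\le\lambda$. The line $\ell_1$ has bounded coefficients in the coordinates $(w,u)$. So $\ell_1-\ell$, and hence $A_1-A$, have coefficients $O(\sigma\lambda^{-n})$. In particular, the Wronskian of $A_1$ at $\tau_1$ differs from that of $A$ at $\tau_0$ by $O(\lambda+\sigma\lambda^{-n})=o(1)$. By \eqref{eq:scroll}, $|b_1|\ll\sigma\delta_1^\kappa$ on $I_1$.

Finally, let $\ell_1(\tau)+(y,0)\in T$. The vector $y$ corresponds to some $w$ with $|w|\ll\delta_1^\kappa$. For $0\le j<n$, \eqref{eq:thin} gives
\[
\lambda_1^j|A_1^{(j)}(\tau_1)\cdot y|\le\sigma|w\cdot\tilde A^{(j)}(u_1)|+O(\sigma\lambda^{-n}|y|)\ll\sigma\delta_1^\kappa(1+\sigma\lambda^{1-2n})\ll\sigma\delta_1^\kappa .
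\]
Thus $T$ lies in the $\sigma_1$-box determined by $\ell_1$ and $I_1$.
\end{proof}

Starting from \eqref{eq:first}, apply Lemma \ref{lem:box} until $\sigma<\delta^{1-\alpha}$. This takes $O(1/(\alpha\kappa))$ steps. The final boxes are estimated by \eqref{eq:length}, and we conclude that $\cM(\Gamma_\delta)\ll_\alpha\delta^{(1-\alpha)/d_*}$. \qed

\section{Special cases}\label{sec:special}
We use the following dimension count. Suppose that each member of a $p$-dimensional semialgebraic family imposes more than $p$ independent linear conditions on a space of forms. The forms that satisfy the conditions of some member then make up a semialgebraic set of positive codimension. So a generic form satisfies the conditions of no member. For example, a generic form is nonsingular.

\subsection{Proof of Corollary \ref{cor:generic}}
Up to scaling each vector, the linearly independent pairs $(a,v)$ form a family of dimension $2n-2$. If $k\ge2n$, being $2n$-flat imposes $2n-1$ independent conditions. A generic form thus has no $2n$-flat pair. It is then $2n$-regular and has $d(P)\le2n$, so Theorem \ref{thm:sharp} applies.

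Let $k=2n-1$. Up to dilation, the lines not passing through the origin form a family of dimension $2n-3$. Being affine on such a line imposes $2n-2$ independent conditions. On a line through the origin, $P_k$ is never affine and nonconstant. So $d(P)<\infty$ generically, and Theorem \ref{thm:main} applies.

For $k\le2n-2$, put $m_l=\min(2l-3,k-1)$ and consider the form
\[
X_1X_2^{k-1}+\sum_{l=3}^nX_lX_1^{m_l}X_2^{k-1-m_l}.
\]
Restrict it to the line $(u,\,1+b_2u,\,a_3+b_3u,\dots,a_n+b_nu)$. When all the parameters vanish, the restriction is $u$. Its derivatives in the parameters at that point are $(k-1)u^2$ and $u^{m_l},u^{m_l+1}$ for $3\le l\le n$, and their span contains $u^2,\dots,u^k$. By the implicit function theorem, every nearby form is affine and nonconstant on some line. Theorem \ref{thm:main} gives $s(P)=1/2$ for the nonsingular ones. \qed

\subsection{Proof of Corollary \ref{cor:stratum}}
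Let $d>\max(2n,d_0(n,2n))$. We first show that a generic element of $L_{k,d}$ has no $2n$-flat pair other than $(\mathbf e_2,\mathbf e_1)$, up to scaling. The other pairs $(a,v)$ fall into three families.

If $(a_l,v_l)\ne(0,0)$ for some $l\ge3$, we use the multiples of $X_l$, which all lie in $L_{k,d}$. Their restrictions to $a+uv$ have arbitrary coefficients of $u^2,\dots,u^{2n}$. This gives $2n-1$ conditions against $2n-2$ parameters.

If $a,v$ lie in the span of $\mathbf e_1,\mathbf e_2$ and $a_1\ne0$, we use the multiples of $X_1^{k-4}$. Their restrictions have arbitrary coefficients of $u^2,u^3,u^4$. This gives three conditions against two parameters.

In the last family, $a=\mathbf e_2$ and $v=\mathbf e_1+v_2\mathbf e_2$ with $v_2\ne0$. The restrictions of $X_2^k$ and $X_1X_2^{k-1}$ have the same span as $(1+v_2u)^k$ and $(1+v_2u)^{k-1}$. So the coefficients of $u^2,u^3$ are arbitrary, which gives two conditions against one parameter.

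At $(\mathbf e_2,\mathbf e_1)$, condition \eqref{eq:regular} holds for
\[
X_1X_2^{k-1}+\sum_{l=3}^nX_lX_1^{l-1}X_2^{k-l}\in L_{k,d},
\]
whose gradient at $\mathbf e_2+u\mathbf e_1$ is $(1,(k-1)u,u^2,\dots,u^{n-1})$. So it holds generically. The coefficients of $X_1X_2^{k-1}$ and $X_1^dX_2^{k-d}$ are generically nonzero, and then $d(P)=d$. Finally, $L_{k,d}$ contains all the monomials $X_iX_l^{k-1}$. Thus $\nabla P_k(a)=0$ imposes $n$ independent conditions for each $a\ne0$, and a generic element is nonsingular. Now apply Theorem \ref{thm:sharp} with $r=2n$. \qed

\subsection{Proof of Corollary \ref{cor:diagonal}}
By Theorem \ref{thm:main}, we must decide when $\sum_i(a_i+uv_i)^k$ can be affine and nonconstant. For even $k$ this is impossible, since the coefficient of $u^k$ is positive when $v\neq0$.

In general, the sum equals a constant plus $\sum_lc_l(u+t_l)^k$, with at most $n$ distinct numbers $t_l$. It is affine exactly when $\sum_lc_lt_l^j=0$ for $0\le j\le k-2$. If $n<k$, the Vandermonde determinant forces every $c_l$ to vanish, and the sum is constant.

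If $n\ge k$ and $k$ is odd, we use the finite difference
\[
\sum_{l=0}^{k-1}(-1)^l\binom{k-1}{l}(u+l)^k=k!\,u+\text{constant},
\]
in which every coefficient has a real $k$-th root. \qed

\end{document}
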